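\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Problem}{Problem}
\newtheorem{Remark}{Remark}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\ord}{\operatorname{ord}}

\title{Solutions of differential-algebraic equations as zeros of two differential polynomials: application to dimension and order problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every system of polynomial differential-algebraic equations, over a coefficient field containing a nonconstant function, has the same solutions as a system of two equations in the same unknowns. The number two is optimal. The result is then applied to the classical rules for counting the free functions and the constants in a general solution. Ritt's dimension conjecture, which is true for one equation, fails for every larger number of equations. Jacobi's bound, which is true for two unknowns, fails for every larger number of unknowns. We also prove a positive result: the solution set of $r$ homogeneous equations in $n$ unknowns always has differential dimension at least $n-r$.
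\end{abstract}

\section{Introduction}
Consider a nonlinear differential-algebraic equation (DAE)
\begin{equation}\label{eq:dae}
 f_i(x,x',\ldots,x^{(h)})=0,\qquad i=1,\ldots,r,
\end{equation}
where $x=(x_1,\ldots,x_n)$ and the $f_i$ are polynomials whose coefficients may depend on time. We ask what the number and the orders of the equations reveal about the solutions when no regularity is assumed. Solutions are complex valued or, more generally, belong to a differential field. Over the reals the question is vacuous, because equations can be merged into a sum of squares.

For a linear DAE $\frac{d}{dt}Ex=Ax+Bu$ with arbitrary rectangular matrices, Petreczky and Zhuk \cite{PZ} represent all solutions as outputs of a linear system which is unique up to feedback equivalence. The size of that system is controlled by counting. It has at most $\operatorname{rank}E$ states, and by linear algebra its number of inputs is at least the number of unknowns minus the number of equations. A nonlinear theory of the same generality would need the corresponding two rules:
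\begin{itemize}
\item[(A)] every component of the solution set of \eqref{eq:dae} depends on at least $n-r$ free functions;
\item[(B)] if $r=n$, a component without free functions depends on at most $\max_\pi\sum_i\ord_{x_{\pi(i)}}f_i$ constants, where $\pi$ ranges over all permutations.
\end{itemize}
Rule (A) is the dimension conjecture and rule (B) is Jacobi's bound \cite{Jacobi}. They are Problems 10 and 11 in Ritt's book \cite{Ritt50}. The number in (B) also underlies the structural analysis used in DAE solvers \cite{Pryce}.

The aim of this paper is to find out for which sizes of systems these rules hold. Our main result is that there are \emph{two} differential polynomials in $n$ unknowns, for any $n$, whose only common zero is $x=0$. Hence every DAE can be rewritten as two equations without adding unknowns. Ritt proved (A) for $r=1$ and (B) for $n\le2$ \cite{Ritt35,Ritt50}, and it follows that neither range can be enlarged. Our second result shows that counting does remain valid for homogeneous equations of arbitrary degrees and orders: their solution set always has a component with at least $n-r$ free functions.

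The history of (A) and (B) is surveyed in \cite{Ollivier}. Besides the case $n=2$, the bound (B) is known for linear systems \cite{Ritt35,DZ1}, first order systems \cite{Lando}, quasi-regular systems \cite{OS,Ollivier} and generically reduced components \cite{DZ2}. Its analogue for difference equations is true \cite{Hrushovski}. Rule (A) is known for equations with generic coefficients \cite{GLY}. Cohn \cite{Cohn} showed that (B) implies (A). Dupuy and Zureick-Brown \cite{DZ1} proved the converse, and they list both statements as open. Ritt showed that $n+1$ equations suffice to define any solution set in $n$ unknowns. He also found an equation in three unknowns whose general component meets a plane only at the origin \cite[p.~133]{Ritt50}. That example is compatible with (A), because the equation has further, singular, components. Our task is to produce this behavior on all components of one equation simultaneously.

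Several ideas used below have earlier sources. Buium \cite{Buium} showed that a projective curve which varies with time can carry many everywhere defined functions of its points and their derivatives, and this motivates Lemma~\ref{lem:part}. The use of high powers of the coordinates to absorb logarithmic poles is familiar from the construction of jet differentials, see \cite{BD}. Step 3 in the proof of Proposition~\ref{prop:step} is in the spirit of the low power theorem of Ritt and Levi \cite{Ritt50}. The homogeneous case combines the geometric solvability criterion of \cite{PP} with a version of Whitney's condition (a) \cite{Whitney}.

\medskip\noindent\textbf{Outline of the paper.}
Section~\ref{sec:two} contains the reduction to two equations. Section~\ref{sec:app} treats rules (A) and (B), including the homogeneous case. Section~\ref{sec:ex} gives an example in state-space form.

\medskip\noindent\textbf{Notation.}
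All fields have characteristic zero, and $\K=\mathbb{Q}(t)$ with $t'=1$. For a differential field $\F$, the ring of differential polynomials is $\F\{x_1,\ldots,x_n\}$. An element $\theta$ is nonconstant if $\theta'\ne0$. We write $(\cdots)$ for the ideal and $[\cdots]$ for the differential ideal generated by given elements. The value $f(\p)$ of $f$ at a prime ideal $\p$ is its image in the residue field of $\p$. Prime ideals are not assumed to be differential unless we say so. By a \emph{seminorm} on a ring we mean a map into $[0,1]$ such that $|0|=0$, $|1|=1$, $|fg|=|f||g|$ and $|f+g|\le\max(|f|,|g|)$. A seminorm equals $1$ on the nonzero elements of any subfield.

\section{Pairs of equations associated with DAEs}\label{sec:two}
In this section we replace an arbitrary DAE by a pair of equations. The statements are collected in \S\ref{sec:two:main} and proved in \S\ref{sec:two:pf}.

\subsection{Main results}\label{sec:two:main}
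\begin{Definition}
A \emph{solution} of $\Sigma\subseteq\F\{x_1,\ldots,x_n\}$ is a point $x\in\Omega^n$ at which all elements of $\Sigma$ vanish, where $\Omega$ is a differential field extension of $\F$. Two systems are \emph{equivalent} if they have the same solutions.
\end{Definition}
By the differential Nullstellensatz, two systems are equivalent if and only if they generate the same radical differential ideal. By the Ritt--Raudenbush theorem, every system is equivalent to a finite subsystem. Both facts can be found in \cite{Ritt50}.

\begin{Theorem}[Existence]\label{thm:main}
For every $n\ge2$ there exist $P_n,Q_n\in\mathbb{Z}[t]\{x_1,\ldots,x_n\}$ such that, for every differential field $\Omega\supseteq\K$ and every $x\in\Omega^n$,
\[
 P_n(x)=Q_n(x)=0\quad\Longleftrightarrow\quad x=0 .
\]
\end{Theorem}

\begin{Corollary}[Two equations suffice]\label{cor:two}
If $\F$ contains a nonconstant element, then every system $\Sigma\subseteq\F\{x_1,\ldots,x_n\}$ is equivalent to a system of two elements of $\F\{x_1,\ldots,x_n\}$.
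\end{Corollary}

\begin{Remark}[Minimality]\label{rem:min}
Ritt's component theorem \cite[Chapter III]{Ritt50} states that for $f\in\F\{x_1,\ldots,x_n\}\setminus\F$ every component of $f=0$ has differential dimension $n-1$. So one equation cannot define the origin when $n\ge2$. The nonconstant element is needed too. If the coefficients are constant, then $r<n$ equations which vanish at the origin have nonzero constant solutions, by Krull's height theorem.
\end{Remark}

\subsection{Proofs}\label{sec:two:pf}
The essential case is $n=3$. We construct a hypersurface $Y=0$ and a function $X$ on it which has no zero outside the origin and tends to zero at the origin. A power of $X$ is then a polynomial, and it supplies the second equation.

The construction takes two identical steps. In each step we extend the current $X$ to the ambient space, allowing poles on a union of planes $\Delta=0$. We then pass to a new hypersurface on which a product of powers of $\Delta$ and $X$ equals a very high power of $Y$. This forces $X$ to be small away from $\Delta=0$. The main difficulty is to make the poles removable on the new hypersurface.

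\medskip
We work in an auxiliary ring, in which $z_i$ stands for a very high power of $x_i$. Let $\B$ be the polynomial ring over $\K$ in the variables $z_i$ and $\lambda_i^{(j)}$, where $i=1,2,3$ and $j\ge0$. Its derivation is given by
\[
 z_i'=\lambda_iz_i,\qquad (\lambda_i^{(j)})'=\lambda_i^{(j+1)},\qquad \lambda_i=\lambda_i^{(0)} .
\]
Call a monomial \emph{admissible} if, for each $i$, it contains $z_i$ whenever it contains some $\lambda_i^{(j)}$. The admissible monomials span a differential subring $\A\subset\B$. Put $I=(z_1,z_2,z_3)\A$. The following facts are immediate.
\begin{itemize}
\item[(F1)] All $\lambda_i^{(j)}$ belong to $\A[1/z_i]$.
\item[(F2)] If an admissible monomial contains $z_i$, then its square lies in $z_i\A$. Hence it belongs to every prime of $\A$ which contains $z_i$.
\end{itemize}
The local ring of $\A$ at a prime $\p$ is denoted by $\Oo_\p$. It is a differential subring of the fraction field of $\A$. For $c\in\mathbb{Q}\setminus\{0\}$ put
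\[
 \Pi_c=\prod_{1\le i<j\le3}(z_i-cz_j)(z_i-ctz_j).
\]
The next lemma gives a partition of unity with poles on $\Pi_c=0$. It is essential that the pole order $p$ does not depend on the parameter $a$.

\begin{Lemma}\label{lem:part}
Let $N,a\ge1$ and $p=2N+1$. There exist $\sigma_1,\sigma_2,\sigma_3\in\Pi_c^{-p}\A$ with the following properties.
\begin{enumerate}
\item[(i)] $\sum_i\sigma_iz_i^N=1$.
\item[(ii)] If a prime $\p$ contains exactly one of the six factors of $\Pi_c$, then this factor has a unit multiple $y\in\Oo_\p$ such that $\sigma_i\in\Oo_\p+\Oo_\p\,(y')^a/y^p$ for all $i$.
\item[(iii)] Let $\q$ be a differential prime with $\Pi_c\notin\q$. Let its residue field carry a non-archimedean absolute value which is trivial on $\K$ and satisfies $|f'|\le|f|$ for all $f$. Then $|\sigma_i(\q)|\le\varepsilon^{-N}$, where $\varepsilon=\max_i|z_i(\q)|$.
\end{enumerate}
\end{Lemma}
\begin{proof}
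Choose $\chi\in\mathbb{Q}[T]$ such that $T^a$ divides $\chi$ and $(T-1)^a$ divides $1-\chi$. For a pair $i<j$ write $\ell=z_i-cz_j$, $m=z_i-ctz_j$ and $\theta=t(\lambda_i-\lambda_j)$, and define
\begin{equation}\label{eq:rho}
 \rho_{ij}=z_i\Big(\frac{\chi(\theta)}{\ell}+\frac{1-\chi(\theta)}{m}\Big),\qquad
 \rho_{ji}=1-\rho_{ij}=-cz_j\Big(\frac{\chi(\theta)}{\ell}+t\,\frac{1-\chi(\theta)}{m}\Big).
\end{equation}
Direct differentiation gives
\begin{equation}\label{eq:theta}
 \Big(\frac{\ell}{z_j}\Big)'=\frac{z_i}{tz_j}\,\theta,\qquad
 \Big(\frac{m}{tz_j}\Big)'=\frac{z_i}{t^2z_j}\,(\theta-1).
\end{equation}
The elements $\ell m\rho_{ij}$ and $\ell m\rho_{ji}$ are polynomials in $z_i,z_j,\lambda_i,\lambda_j$. They are divisible in $\B$ by $z_i$ and $z_j$ respectively, and their sum is $\ell m$. So each of their monomials which contains $\lambda_i$ or $\lambda_j$ also contains $z_iz_j$. Hence, for either order of the two indices,
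\begin{equation}\label{eq:inA}
 \ell m\rho_{ij}\in\A,\qquad (\ell m\rho_{ij})^{N+1}/z_i^N\in\A,
\end{equation}
and all monomials of these two elements contain $z_i$.

Expand $1=\prod_{i<j}(\rho_{ij}+\rho_{ji})^p$. For a given term, draw an arrow $i\to j$ if the exponent of $\rho_{ij}$ exceeds $N$. Each pair of indices gets one arrow, so there is a path $i\to j\to l$ through all three indices. Choose such a path and assign the term to $i$. The term is divisible by $(\rho_{ij}\rho_{jl})^{N+1}$. Let $\sigma_i$ be $z_i^{-N}$ times the sum of the terms assigned to $i$. Then (i) holds, and $\Pi_c^p\sigma_i\in\A$ by \eqref{eq:inA}.

For (ii), let the factor in $\p$ belong to the pair $i<j$. Then $z_i,z_j\notin\p$, since otherwise both $\ell$ and $m$ would lie in $\p$. Take $y=\ell/z_j$ if $\ell\in\p$, and $y=m/(tz_j)$ if $m\in\p$. By (F1), \eqref{eq:theta} and the choice of $\chi$, we have $\rho_{ij},\rho_{ji}\in\Oo_\p+\Oo_\p(y')^a/y$. Every term has degree $p$ in these two elements. By \eqref{eq:inA}, the factors coming from the other two pairs lie in $\Oo_\p$, including the one, if any, that was divided by a power of a variable. This proves (ii).

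For (iii), we evaluate everything at $\q$. At most one $z_i$ vanishes, because $\Pi_c\ne0$. We claim that for all $i\ne j$
\begin{equation}\label{eq:rhobound}
 |\rho_{ij}|\le|z_i|/\max(|z_i|,|z_j|).
\end{equation}
If $z_i=0$, then \eqref{eq:inA} and (F2) give $\rho_{ij}=0$, $\rho_{ji}=1$, and also $\sigma_i=0$. Now let $i<j$ and $z_iz_j\ne0$. Then $|\theta|\le1$. If $|z_i|\ne|z_j|$, then $|\ell|=|m|=\max(|z_i|,|z_j|)$. If $|z_i|=|z_j|$, then \eqref{eq:theta} gives
\[
 |\chi(\theta)|\le|\theta|\le|\ell|/|z_i|,\qquad |1-\chi(\theta)|\le|\theta-1|\le|m|/|z_i| .
\]
In both cases \eqref{eq:rho} yields \eqref{eq:rhobound} for $\rho_{ij}$ and $\rho_{ji}$. It follows that $|\rho_{ij}|\le1$ and $|\rho_{ij}\rho_{jl}|\le|z_i|/\varepsilon$ whenever $\{i,j,l\}=\{1,2,3\}$. Hence $|\sigma_i|\le|z_i|^{-N}(|z_i|/\varepsilon)^{N+1}\le\varepsilon^{-N}$ if $z_i\ne0$.
\end{proof}

The second lemma turns a function which tends to zero at the origin into a polynomial.

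\begin{Lemma}\label{lem:small}
Let $C$ be a commutative ring and $J=(z_1,z_2,z_3)\subseteq C$. Let $X$ be a section of the structure sheaf over the set of primes which do not contain $J$. Suppose that $|X|<1$ for every seminorm on $C$ with $0<\max_i|z_i|<1$, where $|X|$ is computed in any $C[1/z_i]$ with $|z_i|>0$. Then a positive power of $X$ is the restriction of an element of $J$.
\end{Lemma}
\begin{proof}
View $X$ as an element of $R=\prod_iC[1/z_i]$, and let $\bar C$ be the image of $C$ in $R$. Let $D$ be the subring of $R[1/X]$ generated by the image of $C$ and by $X^{-1}$. We first show that $X^{-1}JD=D$.

If not, this ideal lies in a maximal ideal $\mathfrak n$ of $D$. A minimal prime of $D$ contained in $\mathfrak n$ is the contraction of a prime of $R[1/X]$. The residue field of the latter has a valuation $v$ which is nonnegative on $D$ and positive on $\mathfrak n$. Thus $v(X)\le0$ and $v(z_i)>v(X)$ for all $i$. A map from $R$ to a field factors through some $C[1/z_i]$, so $\gamma=\min_iv(z_i)$ is finite. Choose $i$ with $v(z_i)=\gamma$ and write $X=H/z_i^N$ in $C[1/z_i]$. If $\gamma=0$, then $v(X)\ge0=v(z_i)$, which is false. So $\gamma>0$, and
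\[
 |f|=2^{-\sup\{q\in\mathbb{Q}\,:\,v(f)\ge q\gamma\}}
\]
is a seminorm on $C$ with $\max_j|z_j|=|z_i|=1/2$. Since $v(H)\le N\gamma$, we get $|X|\ge1$, contrary to the hypothesis.

Therefore $1=\sum_{j\ge1}c_jX^{-j}$ for finitely many $c_j\in J$. Multiplying by a high power of $X$ gives $X^d\in\sum_{j<d}JX^j$ in $R$, for some $d\ge1$. Each $X^j$ is a section over the union of the three charts, so a power of $J$ multiplies it into $\bar C$. Hence $J^M\bar C[X]\subseteq\bar C$ for some $M$, and $X^{d(M+1)}\in J^{M+1}\bar C[X]\subseteq J\bar C$.
\end{proof}

For $Y\in I$, let $V(Y)$ be the set of primes of $\A$ which contain $[Y]$ and do not contain $I$. We regard it as an open subscheme of $\operatorname{Spec}(\A/\sqrt{[Y]})$. It is reduced, so a regular function on it is determined by its values. A regular function $X$ on $V(Y)$ has \emph{representatives} $X_i\in\A[1/z_i]$, $i=1,2,3$, which agree with $X$ at the points where $z_i\neq 0$.

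\begin{Definition}
Let $\z$ be a differential ideal of $\A$. A regular function on $V(Y)$ is a \emph{$\z$-small unit} if it has no zero on $V(Y)$ and has representatives $X_i$ such that, for some $P\in I$,
\[
 X_i-P\in\z\,\A[1/z_i],\qquad i=1,2,3 .
\]
\end{Definition}
In particular, a $0$-small unit is given by an element of $I$ without zeros on $V(Y)$.

\begin{Proposition}\label{prop:step}
Let $Y\in I$ and let $\z$ be a differential ideal. Let $\Delta\in\K[z_1,z_2,z_3]$ be a product of pairwise non-proportional linear forms which is divisible by some $\Pi_c$. Assume that no point of $V(Y)$ contains two of these forms, and that $V(Y)$ carries a $([\Delta]+\z)$-small unit. Then there exist $L\ge1$ and $Y^+\in Y^L+\Delta\A$ such that $V(Y^+)$ carries a $\z$-small unit.
\end{Proposition}
\begin{proof}
\textbf{Step 1: construction.}
Let $X_i$ and $P$ be the data of the given unit. Choose $N\ge1$ so large that $H_i=z_i^NX_i$ satisfies
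\begin{equation}\label{eq:H}
 H_i\in z_i\A,\qquad H_i-z_i^NP\in[\Delta]+\z,\qquad i=1,2,3 .
\end{equation}
Every $\p\in V(Y)$ has the following properties:
\begin{itemize}
\item[(a)] $\p$ contains at most one factor of $\Delta$;
\item[(b)] $z_j^NH_i-z_i^NH_j\in\p$ for all $i,j$;
\item[(c)] $H_j\notin\p$ whenever $z_j\notin\p$.
\end{itemize}
These statements express finitely many memberships in the radicals of the ideals $[Y]+(\ell,\tilde\ell)$, $[Y]$ and $[Y]+(H_j)$, where $\ell,\tilde\ell$ are distinct factors of $\Delta$. Each membership uses finitely many derivatives of $Y$. So we can fix an \emph{odd} $k$ such that (a)--(c) hold for every prime $\p\not\supseteq I$ containing $Y,Y',\ldots,Y^{(k-1)}$. Set
\[
 p=2N+1,\qquad \nu=k(2p+1),\qquad a=5\nu,
\]
and let $L>(N+2)\nu$ be a \emph{power of two}. With $\sigma_i$ from Lemma~\ref{lem:part}, define
\begin{equation}\label{eq:Yplus}
 \widetilde X=\sum_i\sigma_iH_i,\qquad G=\Delta^p\widetilde X\in\A,\qquad Y^+=Y^L-(\Delta G^2)^k .
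\end{equation}
By Lemma~\ref{lem:part}(i), for each $j$,
\begin{equation}\label{eq:compare}
 \widetilde X=X_j+\sum_i\sigma_iD_{ij},\qquad D_{ij}=z_j^{-N}(z_j^NH_i-z_i^NH_j).
\end{equation}

\textbf{Step 2: a function without zeros on $V(Y^+)$.}
Let $\p\in V(Y^+)$. The Taylor map $f\mapsto f(s)=\sum_jf^{(j)}(\p)s^j/j!$ is a ring homomorphism from $\A$ to the power series over the residue field of $\p$. It annihilates $[Y^+]$. Hence
\begin{equation}\label{eq:orders}
 L\ord_sY(s)=k\big(\ord_s\Delta(s)+2\ord_sG(s)\big),
\end{equation}
where the zero series has order $\infty$. If $\Delta G\in\p$, then $Y\in\p$. Since $k$ and $L$ are coprime, \eqref{eq:orders} then gives $\ord_sY(s)\ge k$. We have shown that
\begin{equation}\label{eq:abc}
 \text{(a)--(c) hold at every $\p\in V(Y^+)$ which contains $\Delta G$.}
\end{equation}
Suppose that $\Delta\notin\p$ and $G\in\p$, and take $j$ with $z_j\notin\p$. Then $\sigma_i\in\Oo_\p$, and \eqref{eq:compare} together with (b) and (c) gives $\widetilde X(\p)=X_j(\p)\ne0$. This contradicts $G\in\p$. Therefore
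\begin{equation}\label{eq:Gunit}
 \p\in V(Y^+),\ \Delta\notin\p\quad\Longrightarrow\quad G\notin\p .
\end{equation}
Define a function on $V(Y^+)$ by
\[
 X^+(\p)=\begin{cases}\widetilde X(\p)&\text{if }\Delta\notin\p,\\ X_j(\p)&\text{if }\Delta\in\p\text{ and }z_j\notin\p.\end{cases}
\]
By \eqref{eq:abc} and \eqref{eq:Gunit}, it is well defined and has no zero.

\textbf{Step 3: $X^+$ is regular.}
This is clear where $\Delta\ne0$. Let $\Delta\in\p\in V(Y^+)$ and $z_j\notin\p$. By \eqref{eq:abc}, exactly one factor of $\Delta$ lies in $\p$. Moreover, the $D_{ij}$ vanish at all points of $V(Y^+)$ where $\Delta=0$ and $z_j\ne0$. If the factor in $\p$ does not divide $\Pi_c$, then $\sigma_i\in\Oo_\p$, and \eqref{eq:compare} represents $X^+$ near $\p$.

Otherwise Lemma~\ref{lem:part}(ii) gives $\sigma_i=\alpha_i+\beta_i(y')^a/y^p$, where $\alpha_i,\beta_i\in\Oo_\p$ and $y$ is a unit multiple of $\Delta$. Thus
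\begin{equation}\label{eq:local}
 \widetilde X=u+b\,\frac{(y')^a}{y^p},\qquad u=X_j+\sum_i\alpha_iD_{ij},\qquad b=\sum_i\beta_iD_{ij},
\end{equation}
and $u$ is a unit of $\Oo_\p$.

We claim that $y'(\p)=0$. If not, then $\ord_s\Delta(s)=1$. As $L$ is even and $k$ is odd, \eqref{eq:orders} forces $G(s)=0$. The kernel of the Taylor map is then a point of $V(Y^+)$ which contains $G$ but not $\Delta$. This contradicts \eqref{eq:Gunit} and proves the claim.

Now compute in the local differential ring $\Oo_\p/[Y^+]\Oo_\p$. By \eqref{eq:local}, the element $(\Delta G^2)^k$ is congruent modulo $(y')^a$ to a unit times $y^\nu$. Hence
\begin{equation}\label{eq:ideals}
 \big(y^\nu,(y')^{5\nu}\big)=\big(Y^L,(y')^{5\nu}\big).
\end{equation}
For $1\le i\le\nu$, the element $y^{\nu-i}(y')^{2i-1}$ lies in the ideal generated by $y^\nu$ and its first $i$ derivatives. This standard fact \cite[Lemma 1.7]{Kaplansky} follows by induction on $i$, differentiating and multiplying by $y'$. Taking $i=\nu$ and using \eqref{eq:ideals}, we get
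\[
 (y')^{2\nu-1}\in\big(Y^{L-\nu},(y')^{4\nu}\big).
\]
We square this relation and use $L\ge2\nu$ and \eqref{eq:ideals} again:
\[
 (y')^{4\nu-2}\in\big(Y^{L},(y')^{4\nu}\big)=\big(y^\nu,(y')^{4\nu}\big).
\]
Since $y'$ lies in the maximal ideal, it follows that $(y')^{4\nu-2}\in(y^\nu)$. In particular $(y')^a=gy^p$ in this ring, for some $g\in\Oo_\p$. On a neighborhood of $\p$ in $V(Y^+)$, the regular function $u+bg$ equals $\widetilde X$ where $\Delta\ne0$. It equals $X_j$ where $\Delta=0$, because the $D_{ij}$ vanish there. So it represents $X^+$.

\textbf{Step 4: a power of $X^+$ is $\z$-small.}
We apply Lemma~\ref{lem:small} to $C=\A/(\sqrt{[Y^+]}+\z)$ and to the section induced by $X^+$. Let $|\cdot|$ be a seminorm on $\A$ which vanishes on the differential ideal $\sqrt{[Y^+]}+\z$, and suppose that $\varepsilon=\max_i|z_i|\in(0,1)$. We must prove that $|X^+|<1$.

Put $\|f\|=\sup_j|f^{(j)}|$. This is the limit, as $\varrho\uparrow1$, of the multiplicative Gauss norms $\max_j|f^{(j)}/j!|\varrho^j$ of the Taylor series. So it is a seminorm. It vanishes on the same differential ideal, and it satisfies $|f|\le\|f\|$ and $\|f'\|\le\|f\|$.

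We check that $\|z_i\|=|z_i|$. Each derivative of $z_i$ has the form $z_i\mu$, where $\mu$ is a polynomial in the $\lambda_i^{(j)}$. For all $d\ge1$ we have
\[
 |z_i\mu|^d=|z_i|^{d-1}|z_i\mu^d|\le|z_i|^{d-1},
\]
and so $|z_i\mu|\le|z_i|$. Writing $X^+$ as a fraction whose denominator is a power of some $z_i$ with $|z_i|=\varepsilon$, we see that $|X^+|\le\|X^+\|$. We may therefore replace $|\cdot|$ by $\|\cdot\|$, that is, assume $|f'|\le|f|$.

The kernel $\q$ of the seminorm is now a differential prime in $V(Y^+)$. By the quotient rule, the inequality $|f'|\le|f|$ extends to its residue field. Elements of $I$ have seminorm at most $\varepsilon$, and elements of $[\Delta]+\z$ have seminorm at most $|\Delta|$.

If $\Delta\in\q$, then $X^+(\q)=P(\q)$ by \eqref{eq:H}, so $|X^+|\le\varepsilon<1$. If $\Delta\notin\q$, then at $\q$
\[
 X^+-P=\sum_i\sigma_i(H_i-z_i^NP),\qquad \Delta^\nu(X^+)^{2k}=Y^L .
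\]
By \eqref{eq:H} and Lemma~\ref{lem:part}(iii), these identities imply
\[
 |X^+|\le\max(\varepsilon,\varepsilon^{-N}|\Delta|),\qquad |\Delta|^\nu|X^+|^{2k}\le\varepsilon^L .
\]
If $|X^+|\ge1$, the first inequality gives $|\Delta|\ge\varepsilon^N$, and the second then gives $\varepsilon^{N\nu}\le\varepsilon^L$. This is impossible, as $L>N\nu$. Hence $|X^+|<1$.

Lemma~\ref{lem:small} now provides $M\ge1$ and $P^+\in I$ such that the representatives of $(X^+)^M$ are congruent to $P^+$ modulo $(\sqrt{[Y^+]}+\z)\A[1/z_i]$. We are free to change them by elements of $\sqrt{[Y^+]}\,\A[1/z_i]$. So $(X^+)^M$ is a $\z$-small unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Regard linear forms as lines in the projective plane over $\K$. Let $\Delta_2=\Pi_1$. Let $\Delta_1$ be the product of $\Pi_2$ and of one additional line through each point where two lines of $\Delta_2$ meet. We choose the additional lines so that all lines of $\Delta_1\Delta_2$ are distinct. Let $Y_0$ be a line which avoids all intersection points of lines of $\Delta_1\Delta_2$.

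No point of $V(Y_0)$ contains two factors of $\Delta_1$, since together with $Y_0$ they would span all linear forms. The forms $Y_0,\Delta_1,\Delta_2$ have no common projective zero. So for some $N$ there are $v_i\in(\Delta_1,\Delta_2)$ with $v_i\equiv z_i^N\pmod{Y_0}$. The representatives $v_i/z_i^N$, with $P=0$, show that the constant $1$ is a $([\Delta_1]+[\Delta_2])$-small unit on $V(Y_0)$. Proposition~\ref{prop:step} yields $Y_1\in Y_0^L+\Delta_1\A$ and a $[\Delta_2]$-small unit on $V(Y_1)$.

A point of $V(Y_1)$ containing two factors of $\Delta_2$ would contain the additional line through their intersection. It would then contain $\Delta_1$, hence $Y_0$, hence $I$, which is excluded. So Proposition~\ref{prop:step} applies again, with $\Delta=\Delta_2$ and $\z=0$. We obtain $P,Q\in I$ such that
\begin{equation}\label{eq:final}
 P\text{ has no zero on }V(Q).
\end{equation}

Next substitute $z_i=x_i^e$ and $\lambda_i^{(j)}=(ex_i'/x_i)^{(j)}$. The latter expression has denominator $x_i^{j+1}$, whatever the value of $e$. The monomials of $P$ and $Q$ are admissible. So for large $e$ each of them becomes a differential polynomial, which is divisible by $x_i$ whenever the monomial contains $z_i$. Fix such an $e$, and denote the resulting polynomials by $P_3$ and $Q_3$. They vanish at $x=0$.

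Given $x\in\Omega^3$, define a differential $\K$-homomorphism $\varphi:\B\to\Omega$ by
\[
 \varphi(z_i)=x_i^e,\qquad \varphi(\lambda_i)=\begin{cases}ex_i'/x_i&\text{if }x_i\ne0,\\0&\text{if }x_i=0.\end{cases}
\]
Comparing monomial by monomial, we find $\varphi(P)=P_3(x)$ and $\varphi(Q)=Q_3(x)$. If $x\ne0$ and $Q_3(x)=0$, then $\A\cap\ker\varphi\in V(Q)$, and \eqref{eq:final} gives $P_3(x)\ne0$. After multiplication by a nonzero element of $\mathbb{Z}[t]$, the coefficients lie in $\mathbb{Z}[t]$. This settles $n=3$.

Finally, take $(P_2,Q_2)=(x_1,x_2)$, and for $n\ge3$ put
\[
 P_{n+1}=P_3(P_n,Q_n,x_{n+1}),\qquad Q_{n+1}=Q_3(P_n,Q_n,x_{n+1}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
Let $\theta\in\F$ be nonconstant. The derivation $Df=f'/\theta'$ satisfies $D\theta=1$, so $(\mathbb{Q}(\theta),D)$ is isomorphic to $\K$. A differential polynomial with respect to $D$ is also a differential polynomial over $\F$ with respect to the original derivation. Hence Theorem~\ref{thm:main} holds over $\F$. If $\Sigma$ is equivalent to $\{f_1,\ldots,f_s\}$ with $s\ge2$, then it is equivalent to $\{P_s(f_1,\ldots,f_s),\,Q_s(f_1,\ldots,f_s)\}$.
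\end{proof}

\section{Application to the dimension and order problems for DAEs}\label{sec:app}
We now return to rules (A) and (B), and begin with their precise formulation. Let $f_1,\ldots,f_r\in\F\{x_1,\ldots,x_n\}$. The minimal primes over $[f_1,\ldots,f_r]$ are differential and finite in number. They are called the \emph{components} of the system. The \emph{dimension} of a component is the differential transcendence degree of its residue field over $\F$. If the dimension is zero, the ordinary transcendence degree is called the \emph{order}. These two numbers count the free functions and the constants of integration respectively.

\begin{Problem}[Dimension]\label{pr:dim}
Let $1\le r<n$. Does every component of every system of $r$ equations in $n$ unknowns have dimension at least $n-r$?
\end{Problem}

\begin{Problem}[Order]\label{pr:ord}
Let $r=n$. Is the order of every component of dimension zero at most
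\[
 \mathcal J=\max_{\pi\in S_n}\sum_{i=1}^n\ord_{x_{\pi(i)}}f_i\ ?
\]
\end{Problem}
If $x_j$ does not occur in $f_i$, the \emph{weak} convention sets $\ord_{x_j}f_i=0$ and the \emph{strong} convention sets $\ord_{x_j}f_i=-\infty$. The answers are stated in \S\ref{sec:app:main} and proved in \S\ref{sec:app:pf}.

\subsection{Main results}\label{sec:app:main}
\begin{Theorem}\label{thm:dim}
If $\F$ contains a nonconstant element, then the answer to Problem~\ref{pr:dim} is positive if and only if $r=1$. Over an arbitrary $\F$, and for every $n\ge4$, there are two equations with integer coefficients in $n$ unknowns which have a component of dimension one.
\end{Theorem}

\begin{Theorem}\label{thm:ord}
If $\F$ contains a nonconstant element, then the answer to Problem~\ref{pr:ord} is negative for every $n\ge3$, under both conventions. For each $n\ge4$ there is a constant $\kappa$ with the following property. For every $h\ge1$ there are $n$ nonzero equations with a single component, which has order $(n-1)h$, and with $0\le\mathcal J\le2h+2\kappa$ under both conventions.
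\end{Theorem}
In our example for $n=3$, one of the equations is the zero polynomial, which the formulation in \cite{DZ1} permits. We do not decide the case of three nonzero equations in three unknowns.

Next we describe what remains true. A differential polynomial is \emph{homogeneous} of degree $d$ if all its monomials have total degree $d$ in the unknowns and their derivatives. Linear DAEs correspond to $d=1$.

\begin{Theorem}[Homogeneous systems]\label{thm:hom}
Let $\F$ be any differential field, and let $f_1,\ldots,f_r\in\F\{x_1,\ldots,x_n\}$ be homogeneous of positive degrees. Then the system has a component of dimension at least $n-r$. In particular, it has a nonzero solution if $r<n$.
\end{Theorem}
Thus it takes $n$ homogeneous equations to define the origin, whereas two inhomogeneous ones are enough.

\begin{Remark}
Theorem~\ref{thm:hom} cannot be extended to all components. Substitute $x_i/x_4$ for $x_i$ in $P_3$ and $Q_3$, and multiply by a high power of $x_4$. The result is a pair of homogeneous equations in four unknowns. Its solutions with $x_4\ne0$ are given by $x_1=x_2=x_3=0$, so it has a component of dimension one.
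\end{Remark}

\subsection{Proofs}\label{sec:app:pf}
Over a field with a nonconstant element, $P_n$ and $Q_n$ are understood as in the proof of Corollary~\ref{cor:two}.

\begin{proof}[Proof of Theorem \ref{thm:dim}]
The case $r=1$ is Ritt's theorem quoted in Remark~\ref{rem:min}. For $2\le r<n$, the only solution of $P_n,Q_n,Q_n^2,\ldots,Q_n^{r-1}$ is zero.

For the last statement, start from $P_{n-1},Q_{n-1}\in\mathbb{Z}[t]\{x_1,\ldots,x_{n-1}\}$. Replace $t$ by $x_n$ and the derivation by $f\mapsto f'/x_n'$, and multiply by a high power of $x_n'$. The two resulting polynomials have integer coefficients and lie in the prime ideal $[x_1,\ldots,x_{n-1}]$. A component contained in this ideal does not contain $x_n'$. By Theorem~\ref{thm:main}, applied to its residue field with the new derivation, it contains $x_1,\ldots,x_{n-1}$. So $[x_1,\ldots,x_{n-1}]$ is a component, and its dimension is one.
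\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ord}]
Let $n\ge4$, and let $\kappa$ bound the orders of $P_{n-1}$ and $Q_{n-1}$. Put
\begin{gather*}
 f_1=P_{n-1}(x_1^{(h)},\ldots,x_{n-1}^{(h)}),\qquad f_2=Q_{n-1}(x_1^{(h)},\ldots,x_{n-1}^{(h)}),\\
 f_i=x_n^i(x_1+\cdots+x_{n-1})\quad(3\le i<n),\qquad f_n=x_n .
\end{gather*}
This system is equivalent to $x_1^{(h)}=\cdots=x_{n-1}^{(h)}=x_n=0$, which has one component, of order $(n-1)h$. Only $f_1$ and $f_2$ contain derivatives, so $\mathcal J\le2h+2\kappa$. Each of $f_1,f_2$ involves some unknown, by Remark~\ref{rem:min}, and together they involve all of $x_1,\ldots,x_{n-1}$. So they can be matched with two distinct unknowns. The matching extends to all equations, which gives $\mathcal J\ge0$. The bound fails for $h>2\kappa$.

For $n=3$, take $P_3$ and $Q_3$ evaluated at $(x_1^{(h)},x_2^{(h)},x_3^{(h)})$, together with $f_3=0$. The order is $3h$, while $\mathcal J$ is at most $2h$ plus a constant.
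\end{proof}

The proof of Theorem~\ref{thm:hom} is topological and does not use Section~\ref{sec:two}. Let $\partial$ be an arbitrary derivation of the field $\CC$. For a polynomial $g$, let $g^\partial$ be obtained by applying $\partial$ to its coefficients. For an irreducible algebraic set $S\subseteq\CC^n$ and $x\in S$, put
\[
 \tau_xS=\{u\in\CC^n:\ g^\partial(x)+\nabla g(x)\cdot u=0\text{ for all $g$ vanishing on }S\}.
\]
It is enough to let $g$ range over generators of the ideal of $S$. We use the extension theorem for derivations \cite[Chapter VIII, \S5]{Lang} in the following form.
\begin{itemize}
\item[(E)] Let $\Omega\supseteq\CC$ be a field and let $x\in\Omega^n$ be a generic point of $S$. A vector $u\in\Omega^n$ satisfies the equations of $\tau_xS$ if and only if $u=Dx$ for a derivation $D$ of $\Omega$ which extends $\partial$.
\end{itemize}
In particular, these linear equations are generically solvable. Their matrix has constant rank on the smooth locus $S^\circ$. Hence the $\tau_xS$ form a bundle of nonempty affine spaces over $S^\circ$.

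\begin{Lemma}\label{lem:whitney}
Let $T\subsetneq S\subseteq\CC^n$ be irreducible algebraic sets. For all $y$ in a dense Zariski open subset of $T$, and all $v\in\tau_yT$, we have $\operatorname{dist}(v,\tau_xS)\to0$ as $x\to y$ within $S^\circ$.
\end{Lemma}
\begin{proof}
We may assume that $S\ne\CC^n$. Let $Z\subseteq S\times\mathbb{P}^n$ be the closure of the set of pairs $(x,[\eta_0:\eta])$ such that $x\in S^\circ$ and $\eta_0+\eta\cdot u=0$ for all $u\in\tau_xS$. It is an irreducible variety. Let $W$ be a component of $Z\cap(T\times\mathbb{P}^n)$ which dominates $T$.

On the normalized blow-up of $Z$ along $W$, choose a prime divisor $\Gamma$ which dominates $W$. Let $O$ be the local ring of the blow-up at the generic point of $\Gamma$. Choose \'etale coordinates $w_1,\ldots,w_d$ there, with $\Gamma=\{w_1=0\}$. Every derivation $\bar D$ of $\CC(\Gamma)$ extending $\partial$ is induced by a derivation $D$ of $O$ extending $\partial$. Indeed, we can set $Dw_1=0$ and let $Dw_i$ be a lift of $\bar Dw_i$ for $i>1$.

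Scale $(\eta_0,\eta)$ so that its entries lie in $O$ and one of them is a unit. By (E) for $S$, we have $\eta_0+\eta\cdot Dx=0$ in $O$. Hence $\eta_0+\eta\cdot\bar Dx=0$ in $\CC(\Gamma)$. By (E) for $T$, the vector $\bar Dx$ ranges over all solutions of the equations of $\tau_xT$. Therefore
\begin{equation}\label{eq:conormal}
 \eta_0+\eta\cdot v=0\quad\text{for all }v\in\tau_yT
\end{equation}
at generic points $(y,[\eta_0:\eta])$ of $W$, and by continuity at all points of $W$ over $T^\circ$. Remove from $T^\circ$ the images of the components of $Z\cap(T\times\mathbb{P}^n)$ which do not dominate $T$. For the remaining $y$, relation \eqref{eq:conormal} holds on the whole fiber of $Z$ over $y$.

Suppose that, for such a $y$, there are $v\in\tau_yT$ and $x_j\to y$ with $\operatorname{dist}(v,\tau_{x_j}S)\ge\delta>0$. For each $j$ there is an affine function $u\mapsto\eta_0+\eta\cdot u$ which vanishes on $\tau_{x_j}S$ and satisfies $\|\eta\|=1$ and $|\eta_0+\eta\cdot v|\ge\delta$. The ratios $|\eta_0+\eta\cdot v|/\|(\eta_0,\eta)\|$ are bounded away from zero. So a limit point in $Z$ violates \eqref{eq:conormal}.
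\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
\textbf{Existence of a nonzero solution for $r<n$.}
Introducing derivatives as new unknowns adds as many linear homogeneous equations as unknowns. So we may assume that $f_i=f_i(x,x')$, of degree $d_i>0$. The absence of nonzero solutions means that $x_j\in\sqrt{[f_1,\ldots,f_r]}$ for all $j$. This condition does not depend on the differential field containing the coefficients. Hence we may take $\F$ countable, embed it in $\CC$ as an abstract field, extend its derivation to a derivation $\partial$ of $\CC$, and assume that $\F=(\CC,\partial)$.

Suppose that there is no nonzero solution, and write $f=(f_1,\ldots,f_r)$. Let $S\ne\{0\}$ be an irreducible algebraic cone. The points $x\in S$ such that $f(x,u)=0$ for some $u\in\tau_xS$ are not Zariski dense in $S$. Otherwise such a $u$ would exist at the generic point, with entries in the algebraic closure of $\CC(S)$, and (E) would make the generic point a nonzero solution. Note also that $\tau_{\mu x}S=\mu\,\tau_xS$ for $\mu\in\CC\setminus\{0\}$.

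We partition $\CC^n\setminus\{0\}$ into finitely many strata, by descending induction on the dimension $d$. Assume that the complement in $\CC^n$ of the strata already chosen is a closed cone of dimension at most $d$, where $d\ge1$. From each of its $d$-dimensional components $T$, remove the Zariski closure of the following points:
\begin{itemize}
\item the origin, the singular points of $T$, and the points on other components;
\item the points $y$ such that $f(y,\cdot)$ has a zero in $\tau_yT$;
\item the points in the closure $S$ of an earlier stratum, if $T\not\subseteq S$;
\item the points at which the conclusion of Lemma~\ref{lem:whitney} fails for the closure $S$ of an earlier stratum, if $T\subseteq S$.
\end{itemize}
The removed set is a proper closed subcone of $T$, and the rest of $T$ is a new stratum.

For $x\ne0$, put $\tau(x)=\tau_xS$, where $S$ is the closure of the stratum of $x$. The sets $\tau(x)$ are nonempty, closed and convex, and $f(x,\cdot)$ has no zero in $\tau(x)$. Every point sufficiently close to a given $y\neq0$ lies either in the stratum of $y$ or in an earlier stratum whose closure contains that of $y$. So $\tau$ is lower semicontinuous by construction.

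Michael's theorem \cite{Michael} states that a lower semicontinuous map from a paracompact space to the nonempty closed convex subsets of a Banach space has a continuous selection. Let $\Lambda(x)\in\tau(x)$ be such a selection on the unit sphere. Averaging $\mu^{-1}\Lambda(\mu x)$ over $|\mu|=1$, we may assume that $\Lambda(\mu x)=\mu\Lambda(x)$ for $|\mu|=1$. The continuous functions $g_i(x)=f_i(x,\Lambda(x))$ then satisfy $g_i(\mu x)=\mu^{d_i}g_i(x)$ and have no common zero. They define a nowhere vanishing section of the bundle $\Oo(d_1)\oplus\cdots\oplus\Oo(d_r)$ on $\mathbb{P}^{n-1}(\CC)$. Its top Chern class must therefore vanish. But that class is $d_1\cdots d_r$ times the $r$th power of the hyperplane class, which is nonzero for $r<n$. This is a contradiction.

\textbf{The dimension estimate.}
Let $d$ be the largest dimension of a component of the given system. Take two copies of the system in separate unknowns, which gives $2r$ equations in $x_1,\ldots,x_{2n}$. Add $2d+1$ equations $\sum_ja_{ij}x_j=0$, where the $a_{ij}$ are new differential indeterminates adjoined to $\F$.

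Suppose that the enlarged system has a nonzero solution $x$. The differential transcendence degree of $x$ over $\F$ is at most $2d$. Each added equation expresses one of its coefficients through $x$ and the other coefficients. So $(x,a)$ has differential transcendence degree at most
\[
 2d+(2d+1)(2n-1)<2n(2d+1).
\]
This contradicts the independence of the $a_{ij}$. By the first part of the proof, $2r+2d+1\ge2n$. Since $d$ is an integer, $d\ge n-r$.
\end{proof}

\section{Example}\label{sec:ex}
The construction in \cite{PZ} treats the solutions of a linear DAE as output-nulling trajectories of a linear system. We restate Theorem~\ref{thm:main} in that language. Fix $m\ge3$. By the differential Nullstellensatz there are identities
\begin{equation}\label{eq:cert}
 q(t)\,\xi_i^M=\sum_j\big(a_{ij}P_m^{(j)}+b_{ij}Q_m^{(j)}\big),\qquad i=1,\ldots,m,
\end{equation}
in $\mathbb{Z}[t]\{\xi_1,\ldots,\xi_m\}$, with $q\ne0$. Let $h$ bound the orders of $P_m$, $Q_m$ and all the polynomials occurring in \eqref{eq:cert}. Put $x=(\xi,\xi',\ldots,\xi^{(h)})$ and $u=\xi^{(h+1)}$. We obtain a DAE
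\begin{equation}\label{eq:ex}
 \dot x=Ax+Bu,\qquad 0=g(t,x),
\end{equation}
in which $(A,B)$ consists of $m$ chains of integrators and $g=(P_m,Q_m)$ has two polynomial entries.

Let $(x,u)$ be a complex solution of \eqref{eq:ex} on an interval, with $x$ absolutely continuous and $u$ locally integrable, as in \cite{PZ}. Then $\xi$ is of class $C^h$, so \eqref{eq:cert} can be evaluated along it. The right-hand side vanishes. Hence $\xi=0$ outside the finitely many zeros of $q$, and by continuity everywhere. So $x=0$, and $u=0$ almost everywhere.

Thus a controllable linear system with arbitrarily many inputs can have two polynomial outputs whose vanishing forces the state and all inputs to vanish. By Theorem~\ref{thm:hom}, two homogeneous outputs would instead leave a component of dimension at least $m-2$, just as two linear outputs do.

\section{Conclusions}
Over a coefficient field with a nonconstant element, every polynomial DAE is equivalent to two equations, and this number cannot be lowered. The count of inputs and states which is valid for all linear DAEs therefore breaks down at the first sizes not covered by Ritt's theorems. For homogeneous DAEs of any degree, the lower bound on the number of free functions holds for the solution set as a whole, without regularity assumptions. The polynomials $P_3$ and $Q_3$ result from a finite construction with very large exponents. We have not expanded them, and we do not know their smallest possible degrees and orders.

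\end{document}
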